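# BERRY–ESSEEN BOUNDS FOR TOTAL VARIATION IN HIGH DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under conditions on one-dimensional marginals only, the normalized sum of $n$ i.i.d. random vectors in $\mathbf R^d$ is shown to be within $Cd^{3/4}/\sqrt n$ of the normal law in total variation. The exponent is optimal. As a consequence, the problem of Bubeck and Ganguly on Wishart matrices with independent log-concave columns is solved.

## 1. Introduction

Let $X,X_1,\dots,X_n$ be independent identically distributed random vectors in $\mathbf R^d$. We assume that $X$ is isotropic, that is, it has mean zero and identity covariance matrix. Denote by $F_n$ the distribution of
$$S_n=\frac{X_1+\dots+X_n}{\sqrt n},$$
and by $\Phi$ the distribution of a standard normal vector $Z$. The total variation norm is normalized so that $\|F_n-\Phi\|_{\rm TV}\le2$.

In fixed dimension this distance is well understood. It tends to zero once some $F_n$ has an absolutely continuous component, by Prokhorov's theorem [Pr] and its multivariate version, and asymptotic expansions are available [B-C]. Here we ask how fast $d$ may grow with $n$.

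Some moment and smoothness assumptions are needed. For an integer $r\ge3$, consider the condition
$$\big(\mathbf E\,|\langle X,\theta\rangle|^r\big)^{1/r}\le M|\theta|,\qquad\theta\in\mathbf R^d.\tag{1.1}$$
Let $f(t)=\mathbf E\,e^{i\langle t,X\rangle}$. Write $h$ for differential entropy, and $D(\xi)$ for the relative entropy of $\xi$ with respect to the normal law with the same mean and covariance. We assume one of the following two conditions, where $K,\alpha>0$:

**(A)** $|f(t)|\le K|t|^{-\alpha}$ for all $t\ne0$.

**(B)** $D(X)\le Kd$, and $D(\langle X,\theta\rangle)\le K$ for all $\theta\neq0$.

Conditions (1.1) and (A) involve only the one-dimensional marginals of $X$. They require no independence of the coordinates, no spectral gap and no density. The law of $X$ may be carried by a manifold of dimension much smaller than $d$.

**Theorem 1.1.** *Assume (1.1) with $r=6$, and either (A) or (B). Then*
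$$\|F_n-\Phi\|_{\rm TV}\le C\,\frac{d^{3/4}}{\sqrt n},\tag{1.2}$$
*where $C$ depends only on $M,K,\alpha$.*

Thus the normal approximation holds uniformly over all Borel sets when $d=o(n^{2/3})$. Theorem 1.3 below shows that this range cannot be enlarged. For a particular law more can be said in terms of the multivariate skewness
$$\beta=\mathbf E\,\langle X_1,X_2\rangle^3,$$
which is the squared Hilbert–Schmidt norm of the third moment tensor of $X$.

**Theorem 1.2.** *Assume (1.1) with some $r\ge3$, and either (A) or (B). Then*
$$\|F_n-\Phi\|_{\rm TV}\le C\bigg(\sqrt{\frac\beta n}+\frac{d\log(2d)}{n}+n\Big(\frac dn\Big)^{r/2}\bigg),\tag{1.3}$$
*where $C$ depends only on $r,M,K,\alpha$.*

*Suppose further that these parameters are fixed, $r\ge6$, $n\to\infty$ and $d=o(n^{1-2/r})$. Then the distance tends to $0$ if and only if $\beta/n\to0$, and it tends to $2$ if $\beta/n\to\infty$.*

The restriction $d=o(n^{1-2/r})$ is necessary up to a logarithm, even when $\beta=0$ (Proposition 8.2). In particular, fewer than six moments do not suffice in Theorem 1.1.

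Let us compare these statements with earlier results in growing dimension. Portnoy [Po] studied the normal approximation in the range $d^2=o(n)$. For the smaller class of convex sets, where no smoothness is needed, the bound of Bentkus [Be] covers $d=o(n^{2/7})$. Fang and Koike [F-K] extended this to $n^{2/5}$, up to logarithms. Entropic bounds, which control total variation, have been obtained under a Poincaré inequality or log-concavity of $X$; see [C-F-P], [E-M-Z] and, for recent progress, [Ma].

Our main application concerns summands which have no density. Let $\mathbb Y$ be an $m\times n$ matrix whose columns $Y_1,\dots,Y_n$ are independent copies of an isotropic vector $Y$ in $\mathbf R^m$. Consider the Wishart matrix
$$W=\frac1{\sqrt n}\,(\mathbb Y\mathbb Y^T-nI)=\frac1{\sqrt n}\sum_{k=1}^n\,(Y_kY_k^T-I).$$
For Gaussian $Y$, the matrix $W$ becomes Gaussian in total variation exactly when $n/m^3\to\infty$; see [B-D-E-R], [J-L], [R-R]. Bubeck and Ganguly [B-G] proved convergence of the off-diagonal part when all entries of $\mathbb Y$ are i.i.d. and log-concave and $n/(m^3\log^2n)\to\infty$. They asked whether independence of the columns alone is enough.

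The closest result on this question is due to Mikulincer [Mi]. It concerns the Wasserstein distance, and columns which are unconditional and uniformly log-concave. He noted that the general log-concave case seems to require new ideas. The next theorem covers all log-concave laws, includes the diagonal, and has no logarithmic factor.

**Theorem 1.3.** *Let $Y$ be isotropic and log-concave in $\mathbf R^m$, $m\ge3$. Let $G$ be the centered Gaussian symmetric matrix with the same covariance as $W$. Then, with absolute constants $c,C>0$,*
$$c\,\min\Big\{1,\frac{m^3}n\Big\}\le\|\mathcal L(W)-\mathcal L(G)\|_{\rm TV}\le C\sqrt{\frac{m^3}n}.\tag{1.4}$$
*Moreover, the distance tends to $2$ if $n/m^3\to0$.*

Bubeck and Ganguly also raised the analogous question for independent rows. In that case $W$ is not a sum of independent terms, and we do not treat it.

The proof adapts a scheme of Bobkov, Chistyakov and Götze [B-C-G1], who obtained Berry–Esseen bounds in total variation and entropy on the line. They repack the summands into blocks and use an entropy bound to extract a regular piece from the density of each block. They then discard the terms of the convolution which contain too few regular pieces. Their regular piece is obtained by cutting the density at a quantile of its height, and the resulting estimates are in $L^2$. In $\mathbf R^d$, the passage from $L^2$ to $L^1$ costs a factor exponential in $d$.

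We cut the *square root* of the density instead, and we cut it *in frequency*. The entropy bound and the Cramér constant then give a regular piece with Fisher information of order $d$, the same order as for $\Phi$. All later estimates can be made in $L^1$.

Several other ingredients are borrowed. The use of entropy increments to compare a random walk with its shifts comes from the theory of random walks on groups [K-V], [E-K]. Derivatives are distributed among the factors of a convolution as in [B-C-G2]. Lindeberg's method is applied with an intermediate law having a normal component and matching moments, as in [Z].

*Contents*

1. Introduction.
2. Bounds on moment tensors.
3. A general bound on total variation.
4. Cramér constants and entropy of sums.
5. Entropy increments and square roots of densities.
6. Decomposition of block densities and of their convolutions.
7. Proof of Theorem 1.1 and of the bound (1.3).
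8. Lower bounds.
9. Polynomial images of log-concave measures.
10. The case of Wishart matrices.

In Sections 2–8, the letters $C,c$ denote positive constants depending at most on $r,M,K,\alpha$.

## 2. Bounds on Moment Tensors

For a matrix or tensor $A$, we write $\|A\|$ for the Hilbert–Schmidt norm. The operator norm of a matrix is denoted by $\|A\|_{\rm op}$.

**Lemma 2.1.** *Let $X$ satisfy (1.1). For every symmetric matrix $B$ and $2\le j\le r$,*
$$\mathbf E\,|BX|^j\le M^j\,({\rm Tr}\,B^2)^{j/2},\tag{2.1}$$
$$\big\|\mathbf E\,(BX)^{\otimes j}\big\|^2\le\mathbf E\,|\langle BX_1,BX_2\rangle|^j\le M^{2j}\,({\rm Tr}\,B^4)^{j/2}.\tag{2.2}$$

**Proof.** If $b_i$ are the rows of $B$, then $|BX|^2=\sum_i\langle b_i,X\rangle^2$. Minkowski's inequality in $L^{j/2}$ gives (2.1).

By independence, the left-hand side of (2.2) equals $\mathbf E\,\langle BX_1,BX_2\rangle^j$. Conditioning on $X_2$, we get
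$$\mathbf E\,|\langle X_1,B^2X_2\rangle|^j\le M^j\,\mathbf E\,|B^2X_2|^j.$$
Now apply (2.1) to $B^2$. ∎

In particular,
$$\beta=\|\mathbf E\,X^{\otimes3}\|^2\le M^6d^{3/2}.\tag{2.3}$$

Let $\kappa_j$ be the $j$-th cumulant tensor of $X$. Up to permutations of indices, it is a linear combination of tensor products of moment tensors whose orders add up to $j$. The coefficients depend only on $j$. Hence
$$\|\kappa_j\|\le Cd^{j/4},\qquad 2\le j\le r.\tag{2.4}$$

## 3. A General Bound on Total Variation

We first estimate the cost of exchanging one summand when the remaining sum contains $r$ regular factors. The derivative along a vector $\theta$ is denoted by $\partial_\theta$.

**Proposition 3.1.** *Let $w\in W^{1,1}(\mathbf R^d)$ and a symmetric matrix $B$ satisfy*
$$\|w\|_1\le1,\qquad\|\partial_\theta w\|_1\le|B\theta|\quad(\theta\in\mathbf R^d).\tag{3.1}$$
*Then, for any random vectors $\xi,\zeta$ with finite moments of order $r$,*
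$$\big\|w^{*r}*(\mathcal L(\xi)-\mathcal L(\zeta))\big\|_1\le C_r\bigg(\sum_{j=1}^{r-1}\big\|\mathbf E\,(B\xi)^{\otimes j}-\mathbf E\,(B\zeta)^{\otimes j}\big\|+\mathbf E\,|B\xi|^r+\mathbf E\,|B\zeta|^r\bigg).$$

**Proof.** The statement depends on $B$ only through $B^2$. Replacing $B$ by $(B^2+\varepsilon I)^{1/2}$ and letting $\varepsilon\to0$ at the end, we may assume that $B$ is invertible. The change of variables $x\mapsto Bx$ then reduces the claim to $B=I$.

Let $T$ be a linear map from $\mathbf R^d$ to a Euclidean space, and let $\gamma$ be a standard normal vector in that space. By (3.1),
$$\int|T\nabla w|\,dx=\sqrt{\frac\pi2}\ \mathbf E\int|\langle T^*\gamma,\nabla w\rangle|\,dx\le\sqrt{\frac\pi2}\ \mathbf E\,|T^*\gamma|\le\sqrt{\frac\pi2}\,\|T\|.\tag{3.2}$$

Put $v=w^{*r}$, so that $v\in W^{r,1}$. Let $A$ be a tensor of order $j\le r$, viewed as a multilinear form. Placing one derivative on each of $j$ factors of $v$, we obtain
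$$\big\|\langle A,\nabla^jv\rangle\big\|_1\le\int\!\cdots\!\int\big|A\big(\nabla w(x_1),\dots,\nabla w(x_j)\big)\big|\,dx_1\cdots dx_j\le\Big(\frac\pi2\Big)^{j/2}\|A\|.\tag{3.3}$$
For the last inequality, integrate in the order $x_j,\dots,x_1$. When integrating over $x_i$, apply (3.2) to the map
$$y\mapsto A\big(\nabla w(x_1),\dots,\nabla w(x_{i-1}),y,\cdot,\dots,\cdot\big),$$
which takes values in tensors of order $j-i$.

Taylor's formula in $L^1$ gives, for $y\in\mathbf R^d$,
$$\bigg\|v(\cdot-y)-\sum_{j=0}^{r-1}\frac{(-1)^j}{j!}\langle y^{\otimes j},\nabla^jv\rangle\bigg\|_1\le\frac{\|\partial_y^rv\|_1}{r!}\le\frac{|y|^r}{r!}.$$
Average this expansion over $y=\xi$ and over $y=\zeta$, and subtract. The claim follows from (3.3) with $A=\mathbf E\,\xi^{\otimes j}-\mathbf E\,\zeta^{\otimes j}$. ∎

Let $\varphi_\tau$ be the centered normal density with covariance $\tau I$. It satisfies (3.1) with $B=\tau^{-1/2}I$.

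## 4. Cramér Constants and Entropy of Sums

Conditions (A) and (B) will be used only through the following consequences.

**Proposition 4.1.** *Under (A) or (B), there is $K_1\ge1$, depending only on $K,\alpha$, such that*
$$1-|f(t)|^2\ge K_1^{-1}\min\{1,|t|^2\},\qquad t\in\mathbf R^d,\tag{4.1}$$
$$D(S_b)\le K_1d\qquad\text{for all integers }b\ge K_1d.\tag{4.2}$$

**Proof.** Assume (B). Proposition 6.2 of [B-C-G1] states that a real random variable $\xi$ of variance one satisfies
$$|\mathbf E\,e^{is\xi}|\le1-c_0\min\{1,s^2\}\,e^{-4D(\xi)},$$
with an absolute constant $c_0>0$. Applied to the marginals of $X$, this gives (4.1). The entropy power inequality gives $D(S_b)\le D(X)$, and hence (4.2).

Now assume (A). Choose $T\ge1$ so that
$$K|t|^{-\alpha}\le\min\big\{\tfrac12,\ (1+|t|^2)^{-\alpha/4}\big\}\qquad\text{for }|t|\ge T.$$
Since $1-\cos2x\le4(1-\cos x)$, we have $1-|f(2t)|^2\le4(1-|f(t)|^2)$. Given $0<|t|\le T$, take $j\ge0$ with $T\le2^j|t|\le2T$. Then
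$$1-|f(t)|^2\ge\frac34\,4^{-j}\ge\frac{3|t|^2}{16T^2}.$$
This proves (4.1). It also shows that, for all $t$,
$$|f(t)|\le(1+|t|^2)^{-a},\qquad a=\min\Big\{\frac\alpha4,\frac3{32T^2}\Big\}.$$

Let $ab\ge d+2$. By Fourier inversion, $X_1+\dots+X_b$ has a density bounded by
$$(2\pi)^{-d}\int(1+|t|^2)^{-ab}\,dt=(2\pi)^{-d}\pi^{d/2}\,\frac{\Gamma(ab-d/2)}{\Gamma(ab)}\le(2\pi ab)^{-d/2}.$$
Here we used $(\log\Gamma)'(x)\ge\log(x-1)$ and $ab-d/2-1\ge ab/2$. The entropy of this sum is therefore at least $\frac d2\log(2\pi ab)$, which means that $D(S_b)\le\frac d2\log(e/a)$. ∎

## 5. Entropy Increments and Square Roots of Densities

To a random vector $V$ with density $p_V$ we associate the measure
$$\nu_V(dt)=(2\pi)^{-d}\,|\hat u(t)|^2\,dt,\qquad u=\sqrt{p_V},$$
where $\hat u$ is the Fourier transform in $L^2$. By Plancherel's theorem, $\nu_V$ is a probability measure. An entropy increment controls where it is concentrated.

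**Lemma 5.1.** *Let $V=U+X$, where $U$ is independent of $X$, and both $U$ and $V$ have densities with finite entropy. Then*
$$\int\big(1-|f(t)|^2\big)\,\nu_V(dt)\le h(V)-h(U).\tag{5.1}$$

**Proof.** The right-hand side is the mutual information
$$I(X;V)=\mathbf E\int p_U(x-X)\log\frac{p_U(x-X)}{p_V(x)}\,dx.$$
For any two probability densities $p_1,p_2$, Jensen's inequality gives
$$\int p_1\log\frac{p_1}{p_2}\ge-2\log\int\sqrt{p_1p_2}\ge\int(\sqrt{p_1}-\sqrt{p_2})^2.$$
Put $u_0=\sqrt{p_U}$. Then
$$h(V)-h(U)\ge\mathbf E\,\|u_0-u(\cdot+X)\|_2^2=(2\pi)^{-d}\int\mathbf E\,\big|\hat u_0(t)-e^{-i\langle t,X\rangle}\hat u(t)\big|^2\,dt.$$
For fixed $t$, the last expectation is at least the variance of $e^{-i\langle t,X\rangle}\hat u(t)$. This variance equals $(1-|f(t)|^2)\,|\hat u(t)|^2$. ∎

**Proposition 5.2.** *Assume (A) or (B). Let $b\ge K_1d$ and $V=X_1+\dots+X_{2b}$. Then*
$$\int\min\{1,|t|^2\}\,\nu_V(dt)\le\frac{Cd}b.\tag{5.2}$$

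**Proof.** Put $h_k=h(X_1+\dots+X_k)$. By (4.2), these entropies are finite for $k\ge b$. For $k>b$, the increments
$$h_k-h_{k-1}=I(X_1;X_1+\dots+X_k)$$
are non-increasing, by the data processing inequality. Also $h_{2b}\le\frac d2\log(4\pi eb)$, since the normal law maximizes entropy for a given covariance. Consequently,
$$h_{2b}-h_{2b-1}\le\frac{h_{2b}-h_b}b\le\frac1b\Big(\frac d2\log2+D(S_b)\Big)\le\frac{Cd}b.$$
It remains to combine (5.1) with (4.1). ∎

## 6. Decomposition of Block Densities and of Their Convolutions

Set $b=\lfloor n/(8r)\rfloor$, and assume that
$$b\ge K_1d.\tag{6.1}$$
Then $n\ge8r$, $d\le n$ and $b\ge n/(16r)$. Any collection of at least $n/2$ summands contains $2r$ disjoint blocks of size $2b$. Let $p$ be the density of one normalized block, $(X_1+\dots+X_{2b})/\sqrt n$.

**Proposition 6.1.** *There are a decomposition $p=q+\rho$ and a positive semidefinite matrix $J$ such that $q\in W^{1,1}$ and*
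$$\|q\|_1\le1,\qquad\|\rho\|_1\le C\sqrt{d/n},\qquad\|\partial_\theta q\|_1\le\langle J\theta,\theta\rangle^{1/2},\qquad{\rm Tr}\,J\le Cd.$$

**Proof.** Let $V$ be as in Proposition 5.2, and $u=\sqrt{p_V}$. Define a smooth real function $g$ by $\hat g=\hat u\,1_{\{|t|\le1\}}$. Then $\|g\|_2\le1$, and (5.2) says that
$$\|u-g\|_2^2+\int|\nabla g|^2\,dx\le\frac{Cd}b.$$
By the Cauchy–Schwarz inequality,
$$\|p_V-g^2\|_1\le2\|u-g\|_2,\qquad\|\partial_\theta(g^2)\|_1\le2\|\partial_\theta g\|_2.$$
All the assertions therefore hold with
$$q(x)=n^{d/2}g(x\sqrt n)^2,\qquad J=4n\int\nabla g\,(\nabla g)^T\,dx.\qquad∎$$

The remainder $\rho$ is too large to be discarded at each of $n$ replacement steps. Using several blocks raises its size to a sufficiently high power.

**Proposition 6.2.** *There are integrable functions $\lambda$ and $\sigma$ such that*
$$p^{*2r}=q^{*r}*\lambda+\sigma,\qquad\|\lambda\|_1\le C,\qquad\|\sigma\|_1\le C(d/n)^{r/2}.\tag{6.2}$$

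**Proof.** Expand $(q+\rho)^{*2r}$ and put
$$\lambda=\sum_{j=r}^{2r}\binom{2r}j\,q^{*(j-r)}*\rho^{*(2r-j)},\qquad\sigma=\sum_{j=0}^{r-1}\binom{2r}j\,q^{*j}*\rho^{*(2r-j)}.$$
We have $\|q\|_1\le1$ and $\|\rho\|_1\le\min\{2,C\sqrt{d/n}\}$. Each term of $\sigma$ contains more than $r$ factors $\rho$, and the bounds follow. ∎

Only the trace of $J$ has been controlled, so some of its eigenvalues may be of order $d$. A small normal component truncates them.

**Lemma 6.3.** *For $\tau\ge0$, the function $w=q*\varphi_\tau$ (with $w=q$ if $\tau=0$) satisfies (3.1) with a matrix $B$ such that*
$${\rm Tr}\,B^2\le Cd,\qquad\|B^2\|_{\rm op}\le C\min\{d,1/\tau\}.$$

**Proof.** For $\tau=0$, take $B=J^{1/2}$. For $\tau>0$, write $\theta=\theta_1+\theta_2$, where $\theta_2$ is the projection of $\theta$ onto the span of the eigenvectors of $J$ with eigenvalues greater than $1/\tau$. Differentiating $q$ along $\theta_1$ and $\varphi_\tau$ along $\theta_2$, we get
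$$\|\partial_\theta w\|_1\le\langle J\theta_1,\theta_1\rangle^{1/2}+\tau^{-1/2}|\theta_2|\le|B\theta|.$$
Here $B^2=2\min\{J,1/\tau\}$, the minimum being taken eigenvalue by eigenvalue. ∎

## 7. Proof of Theorem 1.1 and of the Bound (1.3)

If (6.1) fails, then $d/n\ge c$ and (1.3) is trivial. So assume (6.1).

Let $\eta$ be a Bernoulli variable with $\mathbf P\{\eta=1\}=\frac18$. With $\eta,X,Z$ independent, put
$$\widetilde X=\frac Z{\sqrt2}+2\eta X.$$
This vector is isotropic, and $\mathbf E\,\widetilde X^{\otimes3}=\mathbf E\,X^{\otimes3}$. It satisfies (1.1) with a constant depending only on $M$ and $r$. Let $\widetilde X_1,\dots,\widetilde X_n$ be independent copies of $\widetilde X$, independent of the $X_k$, and let $\widetilde F_n$ be the law of their normalized sum.

**Lemma 7.1.** *We have*
$$\|F_n-\widetilde F_n\|_{\rm TV}\le C\Big(\frac{d\log(2d)}n+n\Big(\frac dn\Big)^{r/2}\Big).$$

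**Proof.** For $1\le k\le n$, put
$$U_k=\frac{\widetilde X_1+\dots+\widetilde X_{k-1}+X_{k+1}+\dots+X_n}{\sqrt n},$$
$$\Delta_k=\big\|\mathcal L(U_k+X_k/\sqrt n)-\mathcal L(U_k+\widetilde X_k/\sqrt n)\big\|_{\rm TV}.$$
Then $\|F_n-\widetilde F_n\|_{\rm TV}\le\sum_k\Delta_k$. The vector $U_k$ contains an independent normal summand with covariance $\tau_kI$, where $\tau_k=(k-1)/(2n)$.

We claim that there are signed measures $\lambda_k,\sigma_k$ with
$$\mathcal L(U_k)=w_k^{*r}*\lambda_k+\sigma_k,\qquad\|\lambda_k\|_{\rm TV}\le C,\qquad\|\sigma_k\|_{\rm TV}\le C(d/n)^{r/2},\tag{7.1}$$
where $w_k$ satisfies (3.1) with a matrix $B_k$ such that
$${\rm Tr}\,B_k^2\le Cd,\qquad\|B_k^2\|_{\rm op}\le C\min\{d,n/k\}.\tag{7.2}$$

If $k\le n/2$, then $U_k$ contains at least $n/2$ of the original summands. Its law is therefore the convolution of $p^{*2r}*\varphi_{\tau_k}$ with a probability measure. The claim follows from (6.2) and Lemma 6.3, with $w_k=q*\varphi_{\tau_k/r}$. For $k=1$ we use $d\le n$, and for $k\ge2$ we use $\tau_k\ge k/(4n)$.

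If $k>n/2$, then $\tau_k\ge\frac18$. In this case take $w_k=\varphi_{\tau_k/r}$ and $\sigma_k=0$.

By (7.2),
$$a_k:=\frac{{\rm Tr}\,B_k^4}{n^2}\le\frac{Cd}{n^2}\min\Big\{d,\frac nk\Big\}\le C.$$
Apply Proposition 3.1 with $\xi=X/\sqrt n$ and $\zeta=\widetilde X/\sqrt n$. The terms of order $j\le3$ vanish. By (2.2), a term of order $4\le j\le r-1$ is at most $Ca_k^{j/4}\le Ca_k$. By (2.1), the two terms of order $r$ are at most $C(d/n)^{r/2}$. Together with (7.1), this gives
$$\Delta_k\le Ca_k+C(d/n)^{r/2}.$$
To finish, sum over $k$ and use
$$\sum_{k=1}^n\min\{d,n/k\}\le\int_0^n\min\{d,n/x\}\,dx=n(1+\log d).\qquad∎$$

**Lemma 7.2.** *We have*
$$\|\widetilde F_n-\Phi\|_{\rm TV}\le C\Big(\sqrt{\frac\beta n}+\frac dn+n\Big(\frac dn\Big)^{r/2}\Big).$$

**Proof.** Replace the vectors $\widetilde X_k$ one at a time by independent standard normal vectors. At every step, the other $n-1$ normalized summands contain an independent normal component with covariance $\frac14I$. So Proposition 3.1 applies with $w=\varphi_{1/(4r)}$ and $B=2\sqrt r\,I$.

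The first two moments agree, and the third moment tensors differ by $\mathbf E\,X^{\otimes3}$. By Lemma 2.1, one step costs at most
$$C\bigg(\frac{\sqrt\beta}{n^{3/2}}+\sum_{j=4}^{r-1}\Big(\frac d{n^2}\Big)^{j/4}+\Big(\frac dn\Big)^{r/2}\bigg).$$
The middle sum is at most $Cd/n^2$, and there are $n$ steps. ∎

Adding the two lemmas gives (1.3).

**Proof of Theorem 1.1.** Put $x=d^{3/4}/\sqrt n$. We may assume that $x\le1$. For $r=6$, the three terms in (1.3) are at most $M^3x$, $Cx^2$ and $x^4$, where the first bound comes from (2.3). This proves (1.2). ∎

## 8. Lower Bounds

We now show that skewness is an actual obstruction to convergence. No smoothness is needed for this.

**Proposition 8.1.** *Assume (1.1) with $r=6$. Put $\mu=\sqrt{\beta/n}$ and*
$$v=6+C\Big(\frac dn+\frac{d^{3/2}}{n^2}\Big),$$
*with a suitable $C=C(M)$. If $\beta>0$, then*
$$\|F_n-\Phi\|_{\rm TV}\ge\max\Big\{\frac{\mu^2}{2v+\mu^2},\ 2-\frac{16v}{\mu^2}\Big\}.\tag{8.1}$$

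**Proof.** Define the symmetric Hermite tensors $H_j$ by
$$e^{\langle t,x\rangle-|t|^2/2}=\sum_{j\ge0}\frac1{j!}\langle H_j(x),t^{\otimes j}\rangle.$$
The cumulants of $S_n$ are $n^{1-j/2}\kappa_j$. Comparing formal power series up to order six, we find
$$\mathbf EH_2(S_n)=0,\qquad\mathbf EH_3(S_n)=\frac{\kappa_3}{\sqrt n},\qquad\mathbf EH_4(S_n)=\frac{\kappa_4}n,$$
$$\mathbf EH_6(S_n)=\frac{\kappa_6}{n^2}+\frac1n\sum\kappa_3\otimes\kappa_3.\tag{8.2}$$
The sum in (8.2) runs over the ten ways of splitting six indices into two triples.

Let $A=\kappa_3/\sqrt\beta$ and $Q=\langle A,H_3\rangle$. Then $\mathbf EQ(S_n)=\mu$, while $Q(Z)$ has mean $0$ and variance $6$. The product formula for Hermite polynomials (see [N-P]) reads
$$Q^2=\langle A\otimes A,H_6\rangle+9\langle A\otimes_1A,H_4\rangle+18\langle A\otimes_2A,H_2\rangle+6.$$
Here $\otimes_i$ denotes contraction of $i$ indices, and $\|A\otimes_iA\|\le\|A\|^2=1$.

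By (2.4), the terms of $\mathbf EQ(S_n)^2$ involving $\kappa_4$ and $\kappa_6$ are at most $Cd/n$ and $Cd^{3/2}/n^2$. One of the ten splittings in (8.2) contributes $\mu^2$. Each of the other nine contributes $\frac\beta n\,{\rm Tr}\,\Lambda^2$, where $\Lambda=A\otimes_2A$ is positive semidefinite with trace one. For a unit vector $\theta$,
$$\beta\langle\Lambda\theta,\theta\rangle=\mathbf E\,\langle X_1,\theta\rangle\langle X_2,\theta\rangle\langle X_1,X_2\rangle^2\le\big(\mathbf E\,\langle X_1,X_2\rangle^4\big)^{1/2}\le M^4d.$$
Hence $\beta\,{\rm Tr}\,\Lambda^2\le M^4d$, and so ${\rm Var}\,Q(S_n)\le v$.

By the Cauchy–Schwarz inequality,
$$\mu^2=\Big(\int Q\,d(F_n-\Phi)\Big)^2\le\|F_n-\Phi\|_{\rm TV}\,(2v+\mu^2).$$
This is the first bound in (8.1). For the second, Chebyshev's inequality shows that the set $\{Q>\mu/2\}$ has $F_n$-measure at least $1-4v/\mu^2$ and $\Phi$-measure at most $4v/\mu^2$. ∎

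**End of the proof of Theorem 1.2.** If $d=o(n^{1-2/r})$, the last two terms in (1.3) tend to zero and $v$ stays bounded. The remaining assertions follow from (1.3) and (8.1). ∎

The last term in (1.3) reflects a different obstruction: a single large summand may be visible in the sum.

**Proposition 8.2.** *Fix $r\ge3$, and let $d=d(n)$ satisfy $d\,n^{2/r-1}/\log(2d)\to\infty$. There are symmetric isotropic vectors $X$, satisfying (1.1) and (A) with constants depending only on $r$, such that*
$$\liminf_{n\to\infty}\|F_n-\Phi\|_{\rm TV}\ge1/e.$$

**Proof.** Take a symmetric random vector $\varepsilon\in\{-1,1\}^d$ with $2r$-wise independent coordinates, supported on a set $T$ of at most $2(2d)^{2r}$ points. The standard construction is as follows. Evaluate a uniformly random polynomial of degree less than $2r$ at $d$ points of a field with $2^l$ elements, where $d<2^l\le2d$. Turn one bit of each value into a sign, and multiply the whole vector by an independent random sign.

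Let $\eta$ be Bernoulli with mean $1/n$, and put $R=n^{1/r}$. With $Z,\eta,\varepsilon$ independent, define
$$X=\frac{Z+R\eta\varepsilon}{\sqrt{1+R^2/n}}.$$
This vector is symmetric and isotropic, and $|f(t)|\le e^{-|t|^2/4}$. The moment of order $2r$ of $\langle\varepsilon,\theta\rangle$ is the same as for independent signs. Since $\mathbf E\,(R\eta)^r=1$, Khinchine's inequality gives (1.1).

Put $y=R\sqrt{d/(2n)}$, and consider the set
$$E=\Big\{x:\ \max_{z\in T}\,\langle x,z\rangle\ge y\sqrt d\Big\}.$$
We have $\Phi(E)\le|T|\,e^{-y^2/2}\to0$. On the other hand, with probability at least $1/e$, exactly one of $\eta_1,\dots,\eta_n$ is non-zero. Given this event, the normal part of $S_n$ has a non-negative inner product with the corresponding $\varepsilon_k$ with probability $\frac12$, and then $S_n\in E$. Thus $F_n(E)\ge1/(2e)$. ∎

## 9. Polynomial Images of Log-Concave Measures

For polynomials of log-concave vectors, our hypotheses follow from two known one-dimensional results.

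Let $Y$ be log-concave in $\mathbf R^m$, and let $P$ be a real polynomial of degree at most $s$ with $\mathbf EP(Y)=0$ and $\mathbf EP(Y)^2=1$. First, the moments of $P(Y)$ are comparable [Bo], [C-W]:
$$\big(\mathbf E\,|P(Y)|^r\big)^{1/r}\le C(r,s).\tag{9.1}$$
Second, by a theorem of Kosov [K], $P(Y)$ has a density $\psi$ satisfying
$$\int|\psi(x+y)-\psi(x)|\,dx\le C(s)\,|y|^{1/s},\qquad y\in\mathbf R.\tag{9.2}$$
The constants do not depend on $m$ or on the law of $Y$. A shift by $y=\pi/t$ changes the sign of $e^{itx}$, so (9.2) implies
$$|\mathbf E\,e^{itP(Y)}|\le C'(s)\,|t|^{-1/s}.\tag{9.3}$$

**Theorem 9.1.** *Let $Y,Y_1,\dots,Y_n$ be i.i.d. and log-concave in $\mathbf R^m$, and let $P:\mathbf R^m\to\mathbf R^d$ be a polynomial map of degree at most $s$. Put*
$$T_n=\frac1{\sqrt n}\sum_{k=1}^n\big(P(Y_k)-\mathbf EP(Y)\big),$$
*and let $G$ be centered Gaussian with the same covariance. Then*
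$$\|\mathcal L(T_n)-\mathcal L(G)\|_{\rm TV}\le C_s\,\frac{d^{3/4}}{\sqrt n}.$$
*If $P(Y)$ is symmetrically distributed, the distance tends to zero whenever $n\to\infty$ and $d\le n^{1-\delta}$, with $s$ and $\delta>0$ fixed.*

**Proof.** Both laws are carried by the range of the covariance operator $\Sigma$ of $P(Y)$, which has dimension at most $d$. On this subspace put
$$X=\Sigma^{-1/2}\big(P(Y)-\mathbf EP(Y)\big).$$
This change of variables preserves total variation. For each unit vector $\theta$, the marginal $\langle X,\theta\rangle$ is a polynomial in $Y$ of degree at most $s$, with mean zero and variance one. By (9.1) and (9.3), condition (1.1) holds for every $r$, and (A) holds with $\alpha=1/s$.

The first assertion is now Theorem 1.1. For the second, apply (1.3) with $\beta=0$ and any $r\ge3$ such that $2/r<\delta$. ∎

As an example, take $P(Y)=Y^{\otimes s}$. The sample moment tensor of order $s$ of any log-concave law is asymptotically normal in total variation when $n/m^{3s/2}\to\infty$. For odd $s$ and symmetric $Y$, it is enough that $n\to\infty$ and $n\ge m^{s+\delta}$.

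For comparison, the Wasserstein bounds of [Mi], proved for special classes of laws, require $n\gg m^{2s-1}$. The exponents $3s/2$ and $s$ coincide with the thresholds for low-degree polynomial tests found by Kunisky, Moore and Wein [K-M-W] in a related Gaussian model. Total variation bounds for a diluted tensor model with Gaussian coordinates were recently obtained by De and Kunisky [D-K].

## 10. The Case of Wishart Matrices

**Proof of Theorem 1.3.** We work in the Euclidean space of symmetric $m\times m$ matrices, of dimension $d=m(m+1)/2$. The upper bound in (1.4) is Theorem 9.1 for $P(y)=yy^T$.

For the lower bound, note that the covariance operator $\Sigma$ of $YY^T$ is invertible, because $Y$ has a density. Put $X=\Sigma^{-1/2}(YY^T-I)$. We claim that its skewness satisfies
$$cm^3\le\beta\le Cm^3.\tag{10.1}$$
The right-hand inequality is (2.3). For the left-hand one, consider the trilinear form
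$$L(x_1,x_2,x_3)={\rm Tr}\big[(\Sigma^{1/2}x_1)(\Sigma^{1/2}x_2)(\Sigma^{1/2}x_3)\big].$$

The matrix $YY^T-I$ has one eigenvalue $|Y|^2-1$, and $m-1$ eigenvalues equal to $-1$. Using $(y-1)^3\ge(y-1)_+^3-1$ for $y\ge0$ and Jensen's inequality, we get
$$\langle L,\kappa_3\rangle=\mathbf E\,(|Y|^2-1)^3-(m-1)\ge(m-1)^3-m\ge cm^3.\tag{10.2}$$

Since $X_1,X_2,X_3$ are independent and isotropic,
$$\|L\|^2=\mathbf E\,L(X_1,X_2,X_3)^2=\mathbf E\Big({\rm Tr}\prod_{i=1}^3(Y_iY_i^T-I)\Big)^2.$$
The last trace is obtained from $\langle Y_1,Y_2\rangle\langle Y_2,Y_3\rangle\langle Y_3,Y_1\rangle$ by centering successively in $Y_1$, $Y_2$ and $Y_3$. Each centering is an orthogonal projection in $L^2$. By Hölder's inequality and Lemma 2.1 applied to $Y$,
$$\|L\|^2\le\mathbf E\,\langle Y_1,Y_2\rangle^6\le Cm^3.\tag{10.3}$$
As $\beta\ge\langle L,\kappa_3\rangle^2/\|L\|^2$, the estimates (10.2) and (10.3) prove (10.1).

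In Proposition 8.1, $\mu^2$ is therefore of order $m^3/n$, and
$$v\le C\Big(1+\frac{m^2}n+\frac{m^3}{n^2}\Big)\le C(1+\mu^2).$$
The first bound in (8.1) now gives the left-hand side of (1.4).

Finally, suppose that $n/m^3\to0$, so that $m\to\infty$. If $n<m$, the matrix $W+\sqrt n\,I$ is singular, while $G+\sqrt n\,I$ is almost surely invertible. The distance then equals $2$. If $n\ge m$, then
$$\frac v{\mu^2}\le C\Big(\frac n{m^3}+\frac1m\Big)\to0,$$
and the second bound in (8.1) shows that the distance tends to $2$. ∎
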